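\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{introthm}{Theorem}
\renewcommand{\theintrothm}{\Alph{introthm}}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\T}{\mathcal T}
\newcommand{\hT}{\widehat{\mathcal T}}
\newcommand{\Q}{\mathcal Q}
\newcommand{\M}{\mathcal M}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\calS}{\mathcal S}
\newcommand{\B}{{\sf B}}
\newcommand{\J}{{\sf J}}
\newcommand{\geo}{{\sf g}}
\newcommand{\ep}{\epsilon}
\newcommand{\Teich}{Teichm\"uller }
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
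\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Mod}{Mod}

\begin{document}

\title[Convex sets containing a typical geodesic]
{A Typical Teichm\"uller Geodesic Has No Proper Convex Neighborhood}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For all but finitely many surfaces, we prove that almost every \Teich ray
begins with a rigid segment: a convex set containing the segment either lies
in its \Teich disk or is the whole \Teich space. It follows that the convex
hull of three random points on a large sphere is the whole space with
probability tending to one.
\end{abstract}

\maketitle

\section{Introduction}

This paper determines the convex subsets of \Teich space that contain a
typical long geodesic segment. Lenzhen and Rafi \cite{LR} proved that lengths
of curves, and therefore balls, are quasi-convex in the \Teich metric. Fortier
Bourque and Rafi \cite{FR} showed that balls need not be convex. Both papers
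record Masur's question of whether such errors can accumulate until the convex
hull of three points is unbounded, or even the whole space. We show that along
a typical geodesic they do accumulate, however small the initial error is.

Let $S$ be a surface of finite type and let $\T(S)$ be its \Teich space with
the \Teich metric. A subset of $\T(S)$ is \emph{convex} if it contains the
geodesic segment between any two of its points. We do not require convex sets
or convex hulls to be closed. Every segment lies in a unique \Teich disk, which
is a convex copy of the hyperbolic plane. Call the segment \emph{rigid} if
every convex set containing it is either contained in this disk or equal to
$\T(S)$.

\begin{introthm}\label{A}
For all but finitely many $S$ and for every $x\in\T(S)$, there is an open dense
set of directions at $x$, of full measure, whose rays begin with a rigid
segment.
\end{introthm}

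Thus, if $y$ is far enough along such a ray, the convex hull of $\{x,y,z\}$ is
$\T(S)$ for \emph{every} $z$ outside the disk through $x$ and $y$, however
close $z$ is to $x$. Example~\ref{Ex:sharp} shows that one has to exclude both
short segments and some directions. The proof does not list the exceptional
surfaces, and we make no claim for any particular small genus.

Theorem~\ref{A} resembles the theorem of Kleiner and Leeb \cite{KL} on
invariant convex sets in symmetric spaces of higher rank, but it involves no
group and concerns a compact segment. Lytchak and Petrunin \cite{LP} found
strong restrictions on the boundaries of convex sets in generic Riemannian
manifolds, and Goodwin \cite{Go} constructed a Hadamard space in which three
points have a non-compact closed hull. In \Teich space, the extreme possibility
in Masur's question is the typical one.

\begin{introthm}\label{B}
For all but finitely many $S$, the following holds. Choose three directions at
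$x\in\T(S)$ independently with respect to Lebesgue measure, and take the points
at distance $r$ in these directions. The probability that their convex hull is
$\T(S)$ tends to $1$ as $r\to\infty$.
\end{introthm}

There is also a consequence for subgroups of the mapping class group $\Mod(S)$.

\begin{introthm}\label{C}
For all but finitely many $S$, there are pseudo-Anosov maps $\phi$, with axes
dense among all \Teich lines, such that the $\phi$--orbit of every point outside
the \Teich disk of $\phi$ has convex hull $\T(S)$. There are convex cocompact
free subgroups of $\Mod(S)$ that preserve no nonempty proper convex set.
\end{introthm}

The proof has an infinitesimal part and a global part. Lytchak and Petrunin
\cite{LP} observed that the tangent cones of a convex set along a geodesic are
closed under interpolation by Jacobi fields. In \S\ref{Sec:Jacobi} we show
that, along suitable \Teich geodesics, repeated interpolation is irreducible
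and \emph{expanding} in the directions transverse to the \Teich disk. The
expansion comes from three long flat cylinders meeting in a pair of pants. It
turns an arbitrarily thin convex set into one of definite size.

In \S\ref{Sec:Growth} we show that a convex set of definite size in a certain
thin part is everything. The surface there has many small subsurfaces. A
geodesic that moves one of them at unit speed can move all the others along
small semicircles. Such a geodesic uses up room in one factor and gains room in
all the others, and with enough factors the gain exceeds the loss. The two
parts are combined in \S\ref{Sec:Main}.

Several tools come from earlier work. Flat surfaces are glued along slits to
exhibit non-convexity in \cite{LR,FR}. Our model differentials are simple cases
of the twisted differentials of \cite{BCGGM}, and our real differentials are
versions, with marked points, of the half-plane differentials of Gupta and Wolf
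\cite{GW}. The monotonicity in Lemma~\ref{Lem:Jacobi} goes back to Forni
\cite{Fo}, and Lemma~\ref{Lem:Graph} is a form of Hadamard's graph transform.

\subsection{Notation}
Punctures are treated as marked points, and $\HH$ is the upper half-plane.
Geodesics are parametrized by a multiplicative time $t>0$, so the distance
between times $t$ and $t'$ is $\frac12|\log(t/t')|$. Products of normed spaces
carry the maximum norm. \emph{Analytic} means real analytic. A linear operator
is \emph{expanding} if all its eigenvalues have modulus greater than one.

\section{Background}

\subsection{Quadratic differentials}
For a quadratic differential $q$ and $\zeta\in\HH$, let $q^\zeta$ be obtained
by composing the natural coordinates of $q$ with $x+iy\mapsto x+\zeta y$. Thus
$q^i=q$. If $q$ is integrable and $\pi(q)$ denotes its underlying surface, then
$\zeta\mapsto\pi(q^\zeta)$ is the \Teich disk of $q$.

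We also need differentials of infinite area. A \emph{piece of type $(g,n)$} is
a closed surface $Y$ of genus $g$ with a distinguished marked point $p$ and a
set $\Sigma$ of $n$ further marked points, where $d=3g-1+n\geq1$. Over every
\Teich space we use, fix local coordinates at the marked points that vary
holomorphically with the surface. Leading coefficients of poles refer to these
coordinates. Put
\[
\hT(Y)=\T(Y)\times\C .
\]
This has complex dimension $d$. We write $V+c$ for the translate of
$V\subset\hT(Y)$ by $c\in\C$ in the second coordinate. Let
$\pi\colon\Q(Y)\to\hT(Y)$ be the bundle whose fiber over $(y,\lambda)$ consists
of the quadratic differentials on $y$ with a triple pole of leading coefficient
$e^\lambda$ at $p$, at most simple poles on $\Sigma$, and no other poles. By
Riemann--Roch it is an affine bundle of rank $d$.

We define $q^\zeta\in\Q(Y)$ by continuing $\lambda$ from $\zeta=i$. It is
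continuous in $(q,\zeta)$. Indeed, $\bar q/|q|$ varies continuously in measure,
so the quasiconformal maps, and with them the natural coordinates of $q^\zeta$,
vary continuously.

A differential, integrable or in $\Q(Y)$, is \emph{principal} if its zeros are
simple and every marked point is a pole. In $\Q(Y)$, and in the spaces of
integrable differentials used below, the principal ones form a connected open
set that is dense in each fiber of $\pi$.

\subsection*{Periods}
On each stratum, the class of $\sqrt q$ in the anti-invariant cohomology of the
canonical double cover, relative to the zeros and the marked points other than
$p$, is a local holomorphic coordinate; see \cite{Ve} and, for higher order
poles, \cite[\S2]{BCGGM}. A triple pole has no residue. If $q$ has coordinate
$a+ib$ with $a,b$ real, then $q^\zeta$ has coordinate $a+\zeta b$.

Let $q$ be principal. The coordinate space is then $H^1_-\otimes\C$, where
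$H^1_-$ is the anti-invariant real cohomology of the closed double cover. The
tangent space to the fiber of $\pi$ consists of the classes of
$\dot q/2\sqrt q$, and this is exactly the space $F$ of anti-invariant
holomorphic one-forms. So $d\pi$ identifies the tangent space at $\pi(q)$ with
$(H^1_-\otimes\C)/F\cong H^1_-$.

For $q\in\Q(Y)$ put $H_q=H^1_-$. For integrable $q$, the plane spanned by
$\re\sqrt q$ and $\im\sqrt q$ corresponds to the tangent line of the \Teich
disk, and we let $H_q$ be its symplectic complement. This corresponds to the
kernel of $q$, viewed as a complex covector. Write $F_\zeta$, $*_\zeta$ and
$\|\cdot\|_\zeta$ for the holomorphic classes, the Hodge star and the Hodge
norm on $H_q$ at $q^\zeta$.

Varying $q$ in the direction $a+ib\in H_q\otimes\C$ moves the path
$\pi(q^{it})$ by the class of $a+itb$ modulo $F_{it}$, that is, by the
\emph{Jacobi field}
\[
t\longmapsto a+G(t)b\in H_q,\qquad G(t)=t\,*_{it}.
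\]

\begin{lemma}\label{Lem:Jacobi}
The operators $G'(t)$ and $G(t)-G(t')$, $t\ne t'$, are invertible. The Jacobi
field with values $u$ at $t$ and $u'$ at $t'$ takes at time $s$ the value
\begin{equation}\label{Eq:M}
Mu+(1-M)u',\qquad M=\big(G(s)-G(t')\big)\big(G(t)-G(t')\big)^{-1}.
\end{equation}
For $\zeta\neq\zeta'$, the map $q\mapsto(\pi(q^\zeta),\pi(q^{\zeta'}))$ is a
local diffeomorphism on the principal part of $\Q(Y)$.
\end{lemma}

\begin{proof}
The intersection form turns $G(t)$ into the quadratic form
\[
t\|b\|_{it}^2=\min\int\big(t^2\beta_1^2+\beta_2^2\big)\,dx\,dy,
\]
where $\beta_1dx+\beta_2dy$ runs over the closed forms representing $b$, in the
natural coordinates of $q$. Its derivative is $2t\int\beta_1^2$, evaluated at
the harmonic representative. If this vanishes, the holomorphic form whose
imaginary part is that representative is a real, hence constant, multiple of
$\sqrt{q^{it}}$. The constant is zero, because $\sqrt q$ either has a pole or
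has been excluded from $H_q$. So $G'(t)$ is definite. This proves the lemma
when $\zeta,\zeta'$ are imaginary, and the general case reduces to this one by
applying an element of $SL_2(\R)$ to $q$.
\end{proof}

\subsection{Gluing}
Near a simple pole and near a triple pole there are unique coordinates $u$ and
$v$, tangent to the fixed ones, in which the differentials are $c\,du^2/u$ and
$c'\,dv^2/v^3$ \cite[\S6]{St}. The plumbing $uv=c'/c$ identifies these two
expressions, so it glues the differentials when $c'/c$ is small. Geometrically,
the tip of a cone of angle $\pi$ is replaced by a flat surface whose end is
isometric to that cone. The result does not depend on where the cut is made.
Hence gluing commutes with $q\mapsto q^\zeta$.

\begin{lemma}\label{Lem:Sum}
Let $q_0,\dots,q_k$ be principal, and let $q$ be obtained by gluing the triple
poles of $\ep q_1,\dots,\ep q_k$ to simple poles of $q_0$. As $\ep\downarrow0$,
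the structure $(H_q,*_{it})$ converges, for each $t$, to the direct sum of the
structures $(H_{q_j},*_{it})$.
\end{lemma}

\begin{proof}
The double covers are branched at poles of odd order. So they degenerate along
separating curves, and their period matrices converge to the direct sum
\cite[Ch.~3]{Fay}. If $q_0$ is integrable, the class of $\sqrt q$ converges to
that of $\sqrt{q_0}$, so the symplectic complements converge as well.
\end{proof}

\subsection{A model for the thin part}
Fix a piece $Y$. A \emph{star} is a multicurve
$\Gamma=\{\gamma_1,\dots,\gamma_N\}$ in $S$ that cuts off disjoint copies
$Y_1,\dots,Y_N$ of $Y$, its \emph{leaves}. Let $Z$ be the remaining component.
Pinching $\gamma_j$ produces marked points $p_j\in Y_j$ and $z_j\in Z$. Put
\[
\M=\T(Z)\times\prod_{j=1}^N\hT(Y_j).
\]
For $R=(R_1,\dots,R_N)\in\R^N$, let $\iota_R$ send
$(z,(y_j,\tau_j))\in\M$ to the marked surface obtained by plumbing, in the
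fixed coordinates, with parameters $e^{\tau_j-R_j}$. We write $R\to\infty$ for
$\min R_j\to\infty$.

Plumbing gives holomorphic coordinates near the stratum of $\Gamma$ in the
augmented \Teich space, modulo twists about $\Gamma$ \cite{HK}. So $\iota_R$
embeds any relatively compact open subset of $\M$ in $\T(S)$ when $R$ is large,
and adding $2\pi i$ to $\tau_j$ is the Dehn twist about $\gamma_j$.

A \emph{model differential} over a point of $\M$ is a tuple
$q=(q_Z,q_1,\dots,q_N)$ of differentials on the components, of one of two
kinds.
\begin{itemize}
\item \emph{Top $Z$:} $q_Z$ is integrable and has a pole at every $z_j$, and
every $q_j$ has a triple pole at $p_j$.
\item \emph{Top $Y_k$:} $q_k$ is integrable and has a pole at $p_k$, and $q_Z$
has a triple pole at $z_k$. For $j\neq k$, $q_Z$ has a simple pole at $z_j$ and
$q_j$ has a triple pole at $p_j$.
\end{itemize}
All other poles are simple and at marked points. At the $j$th node, the leading
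coefficient of the triple pole must be $e^{\tau_j}$ times that of the simple
pole.

For each top, the projection $\Pi$ to $\M$ is a holomorphic submersion. We
define $q^\zeta$ componentwise, continuing each $\tau_j$. A \emph{model
geodesic} is the image of a geodesic of $\HH$ under
$\zeta\mapsto\Pi(q^\zeta)$. A subset of $\M$ is \emph{model convex} if it
contains every arc of a model geodesic whose endpoints it contains.

\begin{lemma}\label{Lem:Model}
There are holomorphic maps $\Pi_R$, defined near any compact set for large $R$
and converging locally uniformly to $\Pi$, such that
$\zeta\mapsto\iota_R\Pi_R(q^\zeta)$ parametrizes part of a \Teich disk.
\end{lemma}

\begin{proof}
Multiply the non-integrable components of $q$ by positive constants so that the
ratio at the $j$th node becomes $s_j=e^{\tau_j-R_j}$, and glue. Let
$\iota_R\Pi_R(q)$ be the resulting surface. The last assertion holds because
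gluing commutes with $q\mapsto q^\zeta$.

This surface is plumbed in the coordinates $u,v$ above, which depend
holomorphically on $q$. If we let the $s_j$ be arbitrary small numbers, we get
a holomorphic family of stable curves. So its coordinates $(z',y_j',s_j')$ in
the fixed plumbing chart are holomorphic in $(q,s)$. At $s=0$ they are
$(z,y_j,0)$, and $s_j'$ vanishes exactly when $s_j$ does. The normal line to
$\{s_j'=0\}$ is the tensor product of the two tangent lines at the node, and
$u,v$ are tangent to the fixed coordinates. Hence $s_j'/s_j\to1$ as $s\to0$,
which gives $\Pi_R\to\Pi$.
\end{proof}

Given convex sets $C_k\subset\T(S)$ and vectors $R^k\to\infty$, their
\emph{limit interior} is the set $D$ of points of $\M$ that have a neighborhood
$V$ with $\iota_{R^k}(V)\subset C_k$ for all large $k$. It is open, and
$\iota_{R^k}$ maps each of its compact subsets into $C_k$ for large $k$.

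\begin{corollary}\label{Cor:Limit}
The limit interior is model convex.
\end{corollary}

\begin{proof}
Suppose $\Pi(q)$ lies between two points $\Pi(q^\zeta)$ and $\Pi(q^{\zeta'})$
of $D$. Take a small local section $f$ of $\Pi$ through $q$. For large $k$,
Lemma~\ref{Lem:Model} and convexity show that $\iota_{R^k}\Pi_{R^k}f$ takes
values in $C_k$. Since $\Pi_{R^k}f$ converges to the identity, its image
contains a fixed neighborhood of $\Pi(q)$.
\end{proof}

\section{Instability of Jacobi Fields}\label{Sec:Jacobi}

We need a way to record finite sequences of geodesic interpolations.

\begin{definition}
Expressions are defined recursively. The variables $x_1,x_2,\dots$ are
expressions at time $1$, and the symbol $o_t$ is an expression at time $t$. If
$w,w'$ are expressions at times $t,t'$ and $s$ lies strictly between $t$ and
$t'$, then $[w,w']_s$ is an expression at time $s$. A \emph{word} is an
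expression at time $1$. It is \emph{supported} in an interval if all its times
lie there.
\end{definition}

Given a principal $q$, we evaluate a word on vectors of $H_q$ by setting
$o_t=0$ and using \eqref{Eq:M} for each bracket. A word in one variable then
gives an \emph{operator} on $H_q$. These operators form a semigroup containing
$0$ and the identity.

To \emph{move} $w$ from time $t$ to time $s$ means to form $[w,o_{t'}]_s$,
where $t'$ lies beyond $s$. This applies an invertible map. Moving $x_1$ and
$x_2$ to times $1\pm\delta$ and then joining them gives an \emph{averaging
word}. Since $G'(1)$ is invertible, its value tends to $(x_1+x_2)/2$ as
$\delta\to0$.

\subsection*{Irreducibility}
Say that $q$ is \emph{spanning} if its operators span $\End(H_q)$. Replacing
every time $t$ by $t^\theta$ changes an operator analytically in $\theta>0$, so
the words supported in any neighborhood of $1$ already have the same span.
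Operators are also analytic in $q$. Hence, if one principal differential is
spanning, then an open dense set of them is.

\begin{proposition}\label{Prop:Span}
For every piece $Y$, some differential in $\Q(Y)$ is spanning.
\end{proposition}

\begin{proof}
Choose a graph in $Y$ whose complement is a disk, with univalent vertices at
$\Sigma\cup\{p\}$ and all other vertices trivalent. Let $E$ be the set of its
edges other than the one ending at $p$. An Euler characteristic count gives
$|E|=2d$.

Let $\ell\in\C^E$ have positive real parts. Lay out the boundary of the disk in
the plane from left to right, using the vector $\ell_e$ for each side of $e$
and horizontal rays for the sides of the edge at $p$. Take the region above
this broken line and identify paired sides by rotations through $\pi$. We get a
principal differential $q_\ell\in\Q(Y)$. The lift of $e$ is a closed curve
$\gamma_e$ with period $2\ell_e$. So the Poincar\'e duals of the $\gamma_e$,
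denoted by the same letters, form a basis of $H=H_{q_\ell}$.

This basis cannot be divided into two symplectically orthogonal subsets.
Indeed, the graph has no loops, since it has only one face. Lifts of edges with
exactly one common vertex cross once. If two edges have two common vertices,
some third edge of $E$ shares exactly one vertex with each.

Take $q=q_{a+ib}$, so that $q^\zeta=q_{a+\zeta b}$. Suppose first that $b$, like
$a$, has positive entries. Then $*_{it}$ converges to the Hodge stars of $q_a$
and $q_b$ as $t\to0$ and $t\to\infty$ respectively. Move from $1$ to $t>1$
using $o_{t'}$ with $t'\to\infty$, and move back using $o_{t'}$ with $t'\to0$.
By \eqref{Eq:M}, the operator tends to $G(1)G(t)^{-1}$. So the span of the
operators contains $*_i*_{it}^{-1}$ for all $t>1$. These maps are self-adjoint
for $\|\cdot\|_i$. By the double commutant theorem, it suffices to show that
for generic $(a,b)$ their commutant $\mathcal C$ consists of scalars.

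Now allow any $b\in\R^E$. For $X\in\mathcal C$, the map
$X'=*_{it}^{-1}X*_{it}$ is independent of $t$. Hence $P=(X+X')/2$ commutes, and
$Q=(X-X')/2$ anticommutes, with every $*_{it}$. Fix $e\in E$. We claim that
\begin{equation}\label{Eq:PQ}
P\gamma_e\in\R\gamma_e\qquad\text{and}\qquad Q\gamma_e=0
\end{equation}
on the nonempty open set where $a_e+b_e<0$ and all other entries of $a+b$ and
$a-b$ are positive.

Put $\xi_0=-a_e/b_e$. The differential $q_{a+\zeta b}$ is defined on the whole
strip $|\re\zeta|<\xi_0$, and also at $\zeta=-\xi_0$. The conditions
$PF_\zeta\subset F_\zeta$ and $QF_\zeta\subset\overline{F_{-\bar\zeta}}$ are
holomorphic in $\zeta$, so they hold throughout the strip. Thus, for real $\xi$
in the strip,
\[
P*_\xi=*_\xi P\qquad\text{and}\qquad Q*_\xi=-*_{-\xi}Q .
\]
Regard $P$ as a map from $\|\cdot\|_\xi$ to itself, and $Q$ as a map from
$\|\cdot\|_\xi$ to $\|\cdot\|_{-\xi}$. Their Hodge adjoints are then, up to
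sign, their symplectic adjoints. So their norms do not depend on $\xi$.

As $\xi\uparrow\xi_0$, only the edge $e$ collapses. The extremal length of
$\gamma_e$ tends to zero, and hence $\|\gamma_e\|_\xi\to0$. A class not
proportional to $\gamma_e$ has a nonzero period on some simple curve disjoint
from $\gamma_e$. The extremal length of that curve stays bounded, so the norm
of the class stays away from zero. Meanwhile $\|\cdot\|_{-\xi}$ converges to a
norm. This proves \eqref{Eq:PQ}.

The space $\mathcal C$ is defined by linear equations that are analytic in
$(a,b)$. Let $r$ be their maximal rank. After \eqref{Eq:PQ} is added to these
equations, the minors of order $r+1$ vanish on an open set, hence everywhere.
So wherever the rank is $r$, \eqref{Eq:PQ} holds for all $X\in\mathcal C$ and
all $e$.

At such a point, every $X\in\mathcal C$ commutes with $*_i$ and is diagonal in
the basis $\{\gamma_e\}$. Since $\mathcal C$ is closed under adjoints, and a
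skew map with real eigenvalues is zero, $X$ is self-adjoint. Its eigenspaces
are therefore symplectically orthogonal. They divide the basis, so there is
only one.
\end{proof}

\subsection*{Three cylinders}
The next example is the source of all the expansion in this paper.

\begin{proposition}\label{Prop:Unstable}
On the piece of type $(0,4)$, some principal differential has an operator of
spectral radius greater than one.
\end{proposition}

\begin{proof}
Choose distinct real numbers $c_1,c_2,c_3$ close to $1$, none equal to their
mean, and put $A_j=A_j(t)=1+itc_j$. On the sphere consider
\[
\frac{f(z)\,dz^2}{(2\pi i)^2z^2(z-1)^2},\qquad
f(z)=A_3^2z^2+(A_2^2-A_1^2-A_3^2)z+A_1^2 .
\]
This differential has two simple zeros, and three half-infinite cylinders with
periods $A_j$. At $t=1$, truncate the cylinders at distance $L$. Close the
first two by folding their boundary circles in half. Attach the third to the
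cylindrical end of $(A_3/2\pi i)^2(1+z)\,dz^2/z^2$. The result is a principal
differential $q$ of type $(0,4)$. For each $t$, the surface $q^{it}$ is
assembled from the same models with $A_j=A_j(t)$, because the models are
determined by their residues. We let $L\to\infty$.

\subsection*{Step 1: the period matrix}
The double cover has genus three. Take a symplectic basis in which $\alpha_j$
is a lift of the $j$th core curve and $\beta_j$ crosses both lifts of the $j$th
cylinder. The periods of $\sqrt{q^{it}}$ are $A_j$ and $B_j$, where
$B_j/L\to B_j^0$. Here $A_j$ and $B_j^0$ are linearly independent polynomials
of degree at most one in $it$, with real coefficients. Let $\omega_j$ be the
normalized holomorphic forms and let $\Omega$ be the period matrix.

The double covers converge to the conic $w^2=f(z)$ with three rational curves
attached, each at two points. The form $\omega_j$ converges to the normalized
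form with poles at the $j$th pair of nodes \cite[Ch.~3]{Fay}. For instance, on
the conic,
\[
2\pi i\,\omega_1\longrightarrow\pm\frac{A_1\,dz}{zw}
=\mp\,d\log\frac{2A_1^2+(A_2^2-A_1^2-A_3^2)z+2A_1w}{z}.
\]
Integrating between the two points at infinity, and using symmetry, we find for
$\{j,k,l\}=\{1,2,3\}$ that
\[
\Omega_{jk}\longrightarrow\Omega^0_{jk}
=\pm\frac1{2\pi i}\log\frac{(A_j+A_k)^2-A_l^2}{(A_j-A_k)^2-A_l^2}.
\]
The signs and the branches will not matter.

By the reciprocity law, $r_j=B_j-\sum_k\Omega_{jk}A_k$ is $\pm2\pi i$ times the
residue of $\omega_j\int\sqrt{q^{it}}$ over the triple pole. On the component
containing this pole, $\omega_1$ and $\omega_2$ tend to zero, and
$2\pi i\,\omega_3$ tends to $\pm dz/(z\sqrt{1+z})$. Hence $r_1,r_2\to0$ and
$r_3\to i\kappa A_3$, where $\kappa=\pm2/\pi$.

\subsection*{Step 2: the Jacobi fields}
Identify $(H_q\otimes\C)/F_{it}$ with $\C^3$ by sending the class with periods
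$(A_j',B_j')$ to the vector with entries
$A_j\big(B_j'-\sum_k\Omega_{jk}A'_k\big)$. Jacobi fields correspond to periods
that are real polynomials of degree at most one in $it$. We use three families
of them:
\begin{itemize}
\item $A'=0$ with $B'$ arbitrary. The entries are $A_jB_j'$.
\item $B'=0$ and $A'_j=v_jB_j^0/L$, with $v\in\R^3$. The entries tend to
$-v_j(B_j^0)^2$.
\item $(A_j',B_j')=u_j(A_j,B_j)$, with $u\in\R^3$. The entries are
$A_j\big(u_jr_j+\sum_k\Omega_{jk}A_k(u_j-u_k)\big)$.
\end{itemize}
So the twelve-dimensional space of Jacobi fields converges to the space of
fields
\[
K_j(t)=p_j(it)+\sum_{k\neq j}A_jA_k\Omega^0_{jk}(u_j-u_k)
+\delta_{j3}\,i\kappa A_3^2u_3,
\]
where the $p_j$ are real polynomials of degree at most two. Put
$g_{jk}(t)=\im(A_jA_k\Omega^0_{jk})/t$. Then
\[
\frac1t\im\begin{pmatrix}K_1\\K_2\end{pmatrix}
=\begin{pmatrix}p_1'(0)\\p_2'(0)\end{pmatrix}
+\Lambda(t)\begin{pmatrix}u_1-u_3\\u_2-u_3\end{pmatrix},\qquad
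\Lambda=\begin{pmatrix}g_{12}+g_{13}&-g_{12}\\-g_{12}&g_{12}+g_{23}\end{pmatrix},
\]
and $\im(K_1+K_2+K_3)/t$ is a constant plus $\kappa(t^{-1}-c_3^2t)u_3$.

Suppose $\Lambda(t)-\Lambda(t')$ is invertible and $K$ vanishes at $t$ and
$t'$. The two formulas give $u=0$, and then $p_j=0$. So the limiting two-point
problem is nondegenerate. Call a word \emph{admissible} if it joins only such
pairs of times. Its operator converges as $L\to\infty$. The limit has as a
quotient the $2\times2$ matrix obtained by evaluating the word with $\Lambda$
in place of $G$. It suffices to find one such matrix with spectral radius
greater than one.

\subsection*{Step 3: two properties of $\Lambda$}
First, $\Lambda(t)^{-1}\to0$ as $t\to0$ and as $t\to\infty$. Indeed,
$\det\Lambda=g_{12}g_{13}+g_{12}g_{23}+g_{13}g_{23}$. As $t\to0$, each
$tg_{jk}$ tends to $\pm(\log3)/2\pi$, so $t\Lambda$ has an invertible limit
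whatever the signs are. Since the $c_j$ are close to $1$, the same holds for
$\Lambda/t$ as $t\to\infty$.

Second, $1,g_{12},g_{13},g_{23}$ are linearly independent. Continue these
functions analytically in $t$ around the point $3i/(c_1+c_2+c_3)$, where
$A_1+A_2+A_3$ vanishes. By the choice of the $c_j$, no other factor in the
logarithms or in their conjugates vanishes there. So $g_{jk}$ changes by a
nonzero multiple of $A_jA_k/t$, and the three polynomials $A_jA_k$ are
independent.

\subsection*{Step 4: expansion}
Let $\calS$ be the closure of the semigroup of $2\times2$ matrices of
admissible words. Fix $t<t'$ with $\Lambda(t)-\Lambda(t')$ invertible. For
$t<s<t'$, let $M_s$ be the matrix \eqref{Eq:M} formed with $\Lambda$. By the
first property, a move using $o_{t''}$ tends to the identity as $t''$ tends to
$0$ or $\infty$. Hence
\begin{equation}\label{Eq:Closed}
M_sT+(1-M_s)T'\in\calS\qquad\text{for all }T,T'\in\calS.
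\end{equation}
By the second property, the $M_s$ span the space of symmetric matrices times a
fixed invertible matrix. So they have no common eigenvector on either side,
even over $\C$, and $\calS$ spans all $2\times2$ matrices.

Suppose that all spectral radii in $\calS$ are at most one. Then
$|\operatorname{tr}TT'|\le2$ for $T,T'\in\calS$, so $\calS$ is bounded. Fix a
vector $v\neq0$ and define a norm on row vectors by
$\|\xi\|=\sup_{T,T'\in\calS}\xi(T-T')v$. By \eqref{Eq:Closed},
\[
\|\xi M_s\|+\|\xi(1-M_s)\|\le\|\xi\|.
\]
An extreme point $\xi$ of the unit ball is therefore an eigenvector of every
$M_s$. This is a contradiction.
\end{proof}

From now on, $I$ is a fixed compact interval, with $1$ in its interior, that
supports the word found in Proposition~\ref{Prop:Unstable}.

\begin{corollary}\label{Cor:Expand}
On every piece of type $(g,n)$ with $g+n\geq4$, there are a principal
differential and a word supported in $I$ whose operator is expanding. The same
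holds for integrable differentials on any surface with at least seven marked
points.
\end{corollary}

\begin{proof}
Such a piece is obtained by gluing pieces to some of the four simple poles in
Proposition~\ref{Prop:Unstable}. By Lemma~\ref{Lem:Sum}, the spectral radius
exceeds one on a nonempty open set of differentials. Choose a spanning $q$ in
this set.

Let $\calS$ be the closure of its semigroup of operators supported in $I$. It
is unbounded, it contains $0$, and averaging words show that it is convex. So
the convex cone $\{T:\R_+T\subset\calS\}$ is nonzero. This cone is invariant
under multiplication by $\calS$ on both sides. Its span is therefore a nonzero
ideal, and so it is all of $\End(H_q)$. Thus the cone has interior and contains
an invertible map. A large multiple of this map is expanding, and so is any
operator close to that multiple.

For the second statement, glue such a piece to one pole of an integrable
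differential on the sphere with four marked points, for which $H_q=0$, and
apply Lemma~\ref{Lem:Sum}.
\end{proof}

\begin{corollary}\label{Cor:Span}
For all but finitely many $S$, an open dense set of the integrable
differentials over $\T(S)$ is spanning.
\end{corollary}

\begin{proof}
If $S$ has at least three marked points, use the gluing just described together
with Proposition~\ref{Prop:Span}. Otherwise we may assume that the genus is at
least eight.

Suppose that no differential is spanning. By Burnside's theorem, the operators
of each $q$ preserve a nonzero proper subspace of $H_q\otimes\C$. Since
Grassmannians are projective varieties, preserving a subspace of dimension $k$
is a closed analytic condition on $q$. So a single $k$ works for all principal
$q$, and for all the limits given by Lemma~\ref{Lem:Sum}.

Glue one spanning piece to an integrable differential in genus two with one
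marked point, for which $\dim H_q=6$. This shows that $k$ or its codimension is
at most $6$. Now glue four spanning pieces of genus at least two to the sphere
with four marked points. This shows that $k$ and its codimension are both at
least $10$, a contradiction.
\end{proof}

\section{Growth of Convex Sets in the Thin Part}\label{Sec:Growth}

\subsection*{Real differentials}
Let $Y$ be any piece. Call $q\in\Q(Y)$ \emph{real} if $\sqrt q$ has real
integral along every path in $Y\setminus\{p\}$ whose endpoints are zeros or
points of $\Sigma$. This is a closed condition. It says that the period
coordinates are real, and so
\[
q^\zeta=q\qquad\text{for all }\zeta\in\HH .
\]
For closed surfaces without further marked points, the following existence
statement is due to Gupta and Wolf \cite{GW}. We derive the version we need
from Strebel's theorem.

\begin{lemma}\label{Lem:Real}
Over every point of $\hT(Y)$ there is a real differential. Over a compact set,
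these can be chosen in a compact subset of $\Q(Y)$.
\end{lemma}

\begin{proof}
Fix $(y,\lambda)$, let $v$ be the coordinate at $p$, and let $p'$ be the point
$v=\ep e^\lambda$, where $\ep>0$. By \cite[\S23]{St} there is a differential
$\phi$ with a double pole at $p$ and at most simple poles on
$\Sigma\cup\{p'\}$, whose closed trajectories fill a dense punctured disk about
$p$. The complement of the disk is a graph containing $\Sigma$, $p'$ and the
zeros. Normalize $\phi=-\ep^{-1}(dw/w)^2$, where $w$ maps the disk onto the
unit disk. Then
\[
\phi=\frac{f(v)\,dv^2}{v^2(v-\ep e^\lambda)},\qquad f(0)=e^\lambda .
\]
Let $h=\ep^{-1/2}\log(1/|w|)$, extended by zero on the graph. Since
$\im\sqrt\phi=\pm dh$, integrals between points of the graph are real.

Lift $w^{-1}$ to the universal cover of the closed surface. In genus zero, put
a point of $\Sigma$ at infinity. We get a univalent function $\psi$ with
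$\psi(0)=0$ that omits a point of modulus $O(\ep)$. Koebe's theorems give
$|\psi(w)|\le C\ep|w|/(1-|w|)^2$. On a fixed annulus about $p$, $|\psi|$ is
bounded below. Since $\log^2|w|\le(1-|w|)^2/|w|$, the function $h$ is bounded
there independently of $\ep$.

Now $h$ is nonnegative and subharmonic away from $p$, and
$|\nabla h|^2=|\phi|$. So Caccioppoli's inequality bounds $\int|\phi|$ on a
smaller annulus. The differentials with polar divisor at most $2p+p'+\Sigma$
form a vector bundle as $p'$ varies, including at $p'=p$. Hence $\phi$
subconverges, as $\ep\to0$, to a real differential over $(y,\lambda)$. All the
bounds are locally uniform in $(y,\lambda)$.
\end{proof}

The real differentials in a stratum form an analytic manifold. In the principal
stratum it has dimension $2d$, and $\pi$ is a local diffeomorphism on it. In
the other strata its dimension is smaller. So the image
$\mathcal O\subset\hT(Y)$ of the real principal differentials is open, and its
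complement is covered by countably many compact subsets of analytic
hypersurfaces.

\subsection*{Semicircles}
If $a$ and $b$ are real, the differential with periods $a+i\ep b$ is sent by
$\zeta$ to the one with periods $a+\ep\zeta b$. As $\zeta$ runs over the unit
semicircle, which is a geodesic of $\HH$, its projection follows approximately
a small round semicircle. We show that no proper open set is convex for all
these paths. Fix $0<\theta<\pi/2$, put $\zeta_\pm=ie^{\pm i\theta}$, and define
\[
\J(V)=\big\{\pi(q):q\in\Q(Y),\ \pi(q^{\zeta_+})\in V,\
\pi(q^{\zeta_-})\in V\big\}.
\]
If $V$ is open, so is $\J(V)$. By Lemma~\ref{Lem:Real}, $\J(V)\supset V$.

\begin{proposition}\label{Prop:Steer}
If $V\subset\hT(Y)$ is open and nonempty and $\J(V)\subset V$, then
$V=\hT(Y)$.
\end{proposition}

\begin{proof}
First, $V$ is the interior of its closure. Let $x$ lie in this interior, and
take a real differential over $x$. For nearby principal $q$ over $x$, both
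points $\pi(q^{\zeta_\pm})$ lie in $\overline V$. By Lemma~\ref{Lem:Jacobi},
each of them is a locally diffeomorphic function of $q$ in the fiber. Since
$\partial V$ is nowhere dense, we can put both in $V$. So
$x\in\J(V)\subset V$.

Suppose now that $\partial V$ is nonempty. There are two cases.

\subsection*{Case 1} Assume $\partial V$ meets $\mathcal O$. Then some open
round ball in $V$, in a holomorphic chart, has a point
$x\in\partial V\cap\mathcal O$ on its boundary. Let $a$ be the periods of a
real principal differential over $x$. Choose a real class $b$ such that $iw$ is
the outer normal of the ball, where $w=d\pi(b)$. For small $\ep>0$ there is a
real $a_\ep$ near $a$ with $\pi(a_\ep+i\ep b)=x$. The two points
\[
\pi(a_\ep+\ep\zeta_\pm b)=x+\ep(\zeta_\pm-i)w+o(\ep)
\]
lie in the ball, because $\im\zeta_\pm<1$. So $x\in\J(V)$, a contradiction.

\subsection*{Case 2} Assume $\partial V$ misses $\mathcal O$. By Baire's
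theorem, near one of its points $\partial V$ is contained in an analytic
hypersurface $X=\{\rho=0\}$. Since $V$ is the interior of its closure, we may
assume that $V=\{\rho<0\}$ there.

The real differentials over $X$ form a countable union of manifolds, each
contained in a stratum. By Sard's theorem, some $x\in X$ is a regular value of
all their projections to $X$. Take $x_k\to x$ in $V$ and real differentials
$q_k$ over $x_k$ that converge to a real $q$ over $x$. Since $T_xX$ is not a
complex subspace, there is a real class $b$, tangent to the stratum of $q$,
such that $w=d\pi(b)$ satisfies $d\rho(w)=0$ and $d\rho(iw)=1$.

Represent $b$ by a smooth closed anti-invariant real form $\eta$ that vanishes
near the zeros and the marked points. For large $k$, the double covers of $q_k$
and $q$ are identified over the support of $\eta$. For $\mu$ in a fixed small
disk, $\sqrt{q_k}+\mu\eta$ defines a differential $q_{k,\mu}$ in the stratum of
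$q_k$. Its periods are affine in $\mu$, so $f_k(\mu)=\pi(q_{k,\mu})$ is
holomorphic. The Beltrami coefficients converge uniformly. Hence $f_k$
converges to the corresponding map for $q$, whose derivative at $0$ is $w$.

Comparing periods gives $(q_{k,i\ep})^\zeta=q_{k,\ep\zeta}$. Define $\ep_k>0$
by $\rho(x_k)=-\ep_k(1+\cos\theta)/2$. For $|\zeta|=1$ we have
\[
\rho\big(f_k(\ep_k\zeta)\big)
=\ep_k\Big(\im\zeta-\frac{1+\cos\theta}2+o(1)\Big).
\]
For large $k$ this is negative at $\zeta_\pm$ and positive at $i$, which again
contradicts $\J(V)\subset V$.
\end{proof}

Put $\J_c(V)=\J(V+c)-c$. Multiplication by positive constants commutes with
$q\mapsto q^\zeta$, so $\J_c$ depends only on $\im c$ modulo $2\pi$.

\begin{corollary}\label{Cor:Uniform}
For nonempty open $V$ and compact $K$ in $\hT(Y)$, there is an $m$ such that
$K\subset\J_{c_m}\cdots\J_{c_1}(V)$ for all $c_1,\dots,c_m\in\C$.
\end{corollary}

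\begin{proof}
Fix $c$. By Proposition~\ref{Prop:Steer}, the increasing open sets $\J_c^n(V)$
exhaust $\hT(Y)$, so one of them contains $K$. Local sections of $\pi$ show
that a compact subset of $\J_c(W)$, with $W$ open, lies in $\J_{c'}(K')$ for
some compact $K'\subset W$ and all $c'$ near $c$. Applying this $n$ times, we
see that any $n$ operations with parameters near $c$ suffice.

Cover the circle of parameters by finitely many such neighborhoods. A long
sequence visits one of them often enough, and the other operations only enlarge
the sets.
\end{proof}

\subsection*{Many leaves}
Now let $Y$ have type $(4,0)$ or $(0,4)$, and fix a relatively compact open
ball $\B\subset\hT(Y)$. For a star whose leaves are copies of $Y$, a
\emph{seed} is a subset of $\M$ of the form
\[
\overline W\times\prod_j(\overline\B+c_j),
\]
where $\overline W\subset\T(Z)$ is a closed ball of any positive radius and
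$c_j\in\C$.

\begin{proposition}\label{Prop:Fill}
There is an $N_0$, depending only on $Y$ and $\B$, with the following property.
For a star with at least $N_0$ leaves, every open model convex set $D$ that
contains a seed is equal to $\M$.
\end{proposition}

\begin{proof}
Choose an open ball $\B'$ with closure in $\B$. Over $\T(Y)$ choose a
continuous family of integrable differentials with a pole at $p$, and consider
all their nonzero complex multiples. Over $\overline{\B'}$ these form a compact
family up to positive scaling. So we can fix $\theta$ so small that passing
from $i$ to $\zeta_\pm$ moves the surface, and the logarithm of the leading
coefficient at $p$, by less than the distance from $\B'$ to $\partial\B$.

Let $m$ be given by Corollary~\ref{Cor:Uniform} for $V=\B'$ and
$K=\overline\B$. The same $m$ works for $\B'+c$ and $\overline\B+c$. Put
$N_0=m+2$.

For each $k$, regard $Z$ as a piece with distinguished point $z_k$. Call
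$z\in\T(Z)$ \emph{good} if it carries a real principal differential $q_Z^{(k)}$
for each of these choices. The good points form an open dense set. Fix a good
$z\in W$, and let $e^{c_{jk}}$ be the leading coefficient of $q_Z^{(k)}$ at
$z_j$.

Suppose that $D\supset\{z\}\times\prod V_j$, where the $V_j$ are open and
$V_k\supset\B+c_k$. We claim that this inclusion remains true after the
replacement
\begin{equation}\label{Eq:Step}
V_k\rightsquigarrow\B'+c_k,\qquad
V_j\rightsquigarrow\J_{c_{jk}}(V_j)\quad(j\neq k).
\end{equation}
Over a point of the new product, take the following model differential with top
$Y_k$. On $Z$ use $q_Z^{(k)}$. On $Y_k$ use the multiple of the chosen
differential that is prescribed by $\tau_k$. On every other leaf use a
differential given by the definition of $\J_{c_{jk}}(V_j)$. Since $q^{(k)}_Z$
is real, $z$ and all the leading coefficients on $Z$ are independent of
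$\zeta$. So the points with parameters $\zeta_\pm$ lie in the old product, and
the claim follows from model convexity.

Apply \eqref{Eq:Step} for $k=1,\dots,m+1$ cyclically. Between two uses of the
same index there are $m$ other steps, and these restore $V_k\supset\B+c_k$. So
the process never stops, and $V_N$ exhausts $\hT(Y_N)$. We may therefore start
again with $V_N=\hT(Y_N)$ and $V_j=\B'+c_j$ for $j<N$. Now the step $k=N$ can
be repeated without shrinking $V_N$, and it exhausts all the other factors.

Consequently the interior $U$ of
$\{z:\{z\}\times\prod\hT(Y_j)\subset D\}$ is nonempty. Regard $Z$ as a piece
with distinguished point $z_1$, and let $(z,\lambda)\in\J(U\times\C)$. Since
principal differentials are dense in each fiber, the differential $q_Z$ in the
definition of $\J$ can be taken to be principal. It then extends to a model
differential with top $Y_1$ over any given point of
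$\{z\}\times\prod\hT(Y_j)$. Hence that point is in $D$. Since
$\J(U\times\C)$ is open, it is contained in $U\times\C$.
Proposition~\ref{Prop:Steer} gives $U=\T(Z)$.
\end{proof}

\begin{theorem}\label{Thm:Seed}
Let $\Gamma$ be a star with at least $N_0+2$ leaves and let $K$ be a seed. If
$R$ is large enough, the convex hull of $\iota_R(K)$ is $\T(S)$.
\end{theorem}

\begin{proof}
Say that a convex set $C$ \emph{absorbs} a multicurve if every point of its
stratum in the augmented \Teich space has a neighborhood whose intersection
with $\T(S)$ lies in $C$.

\subsection*{Step 1} Let $K$ be a seed for any star with at least $N_0$ leaves.
We show that, for large $R$, every convex set $C\supset\iota_R(K)$ absorbs this
star.

For each compact $K'\subset\M$ there is a $\rho$ such that, when
$\min R_j\geq\rho$, the convex hull of $\iota_R(K)$ contains $\iota_R(K')$.
Otherwise the limit interior of a sequence of counterexamples would contradict
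Corollary~\ref{Cor:Limit} and Proposition~\ref{Prop:Fill}. By invariance under
Dehn twists, the same holds for $K+c$ and $K'+c$ when
$c\in(2\pi i\mathbb Z)^N$.

First let $K'$ be the union of the translates of $K$ by at most $2\pi$ in each
$\tau_j$. If $C\supset\iota_R(K)$ for one $R$ with $\min R_j\geq\rho$, then
iteration gives $C\supset\iota_R(K+c)$ for all such $R$ and $c$. Now let $K'$
be arbitrary. We get $C\supset\iota_R(K'+c)$ for all large $R$ and all such
$c$, which means that $C$ absorbs the star.

\subsection*{Step 2} Let $\Gamma'\subset\Gamma$ have at least $N_0$ curves. We
show that $C$ absorbs $\Gamma$ if and only if it absorbs $\Gamma'$.

Suppose $C$ absorbs $\Gamma'$. Fix large values of $R_j$ for the curves not in
$\Gamma'$, and let the others tend to infinity. Then $\iota_R(K)$ approaches a
compact subset of the stratum of $\Gamma'$. So it eventually lies in $C$, and
Step~1 applies.

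Suppose $C$ absorbs $\Gamma$. Take a seed for $\Gamma'$ whose ball
$\overline W$ is close to a surface with nodes at $\Gamma\setminus\Gamma'$. Its
images under the charts for $\Gamma'$ are close to a compact subset of the
stratum of $\Gamma$. So they lie in $C$ for all large $R$, and Step~1 applies
again.

\subsection*{Step 3} Let $C$ be the hull in the theorem. Arrange the handles of
$S$ in a row, followed by the punctures, so that each leaf consists of four
consecutive ones. The group $\Mod(S)$ is generated by twists and half-twists
each of which involves at most two consecutive handles or punctures
\cite[\S4.4]{Primer}. Each generator fixes all but at most two curves of
$\Gamma$. By Step~2 and induction on word length, $C$ absorbs $f(\Gamma)$ for
every $f\in\Mod(S)$.

Let $x\in\T(S)$. The Jenkins--Strebel ray from $x$ with core curves $f(\Gamma)$
and equal heights converges to a point of the stratum of $f(\Gamma)$
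\cite{M75}. So it enters the interior of $C$. The directions of these rays are
dense, by \cite{HM} and the minimality of the action of $\Mod(S)$ on projective
measured foliations. Thus the rays from $x$ that enter the interior of $C$ have
an open dense set of directions. This set contains two opposite directions, so
$x\in C$.
\end{proof}

\section{The Main Theorem}\label{Sec:Main}

\begin{theorem}\label{Thm:Main}
There is a constant ${\sf L}$ such that, for all but finitely many $S$, there
is a nonempty open set $\U\subset\T(S)\times\T(S)$ of pairs that bound rigid
segments of length at most ${\sf L}$.
\end{theorem}

\subsection*{The model segment}
Let $Y$ have type $(4,0)$ or $(0,4)$. Take $q_Y\in\Q(Y)$ and an expanding word
$w_Y$ from Corollary~\ref{Cor:Expand}. For $q$ near $q_Y$,
Lemma~\ref{Lem:Jacobi} lets us evaluate $w_Y$ on points near $\pi(q)$: we set
$o_t=\pi(q^{it})$ and interpolate by the paths of nearby differentials. This
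gives an analytic map that depends continuously on $q$ and has an expanding
fixed point at $\pi(q)$. So there is a ball $\B$ about $\pi(q_Y)$, for a
suitable norm, such that
\begin{equation}\label{Eq:Contract}
\text{for all $q$ near $q_Y$, the inverse map contracts $\overline\B$ into
itself.}
\end{equation}
Take $N_0$ from Proposition~\ref{Prop:Fill}, and fix $N\geq\max(N_0+2,7)$
large enough for both types. Nothing so far depends on $S$.

If the genus of $S$ or its number of punctures is at least $4N$, then $S$
contains a star with $N$ leaves of one of the two types. Take an integrable
$q_Z$ and an expanding word $w_Z$ from Corollary~\ref{Cor:Expand}. Let $q$ be
the model differential $(q_Z,q_Y,\dots,q_Y)$ with top $Z$, and put
$\sigma(t)=\Pi(q^{it})$. Fix times, independent of $S$, with
\[
t_0<t_1<t_2<\min I,\qquad \max I<t_3<t_4 .
\]

Fix $t$ and the area of the top. The map
$(q',t')\mapsto(\Pi(q'^{\,it}),\Pi(q'^{\,it'}))$ is a local diffeomorphism for
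$q'$ near $q$ and $t'\neq t$. Indeed, its derivative is triangular. One
diagonal block is the two-point problem in the hyperbolic plane, and
Lemma~\ref{Lem:Jacobi} handles $H_{q_Z}$ and the leaves.

Since $\Pi_R\to\Pi$ with all derivatives, this has two consequences in the
charts $\iota_R$, which we now omit from the notation. First, \Teich segments
whose endpoints converge to two distinct points of $\sigma$ converge smoothly
to the arc of $\sigma$ between them. Second, let $\geo^R_\nu(x,y)$ be the point
at fraction $\nu\in(0,1)$ of the \Teich segment $[x,y]$. Near such a pair of
points, $\geo^R_\nu$ converges with all derivatives to the corresponding map
$\geo_\nu$ for model geodesics. The derivative of $\geo_\nu$ in either variable
is invertible. Using these maps, we evaluate words on points near a segment,
with $o_t$ the point of the segment at time $t$. If the segment and the inputs
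lie in a convex set, so does the output.

Let $\K(t)\subset T_{\sigma(t)}\M$ be the complex hyperplane of vectors whose
$\T(Z)$--component is annihilated by $q_Z^{it}$. It is complementary to
$\C\dot\sigma(t)$, and the derivatives of $\geo_\nu$ preserve this splitting.
Put $\K=\K(1)$. Then $\sigma$ has the following property.
\begin{itemize}
\item[(E)] For some word in two variables supported in $I$, the derivative
$\K\times\K\to\K$ has a right inverse of norm less than $1/8$.
\end{itemize}
To see this, note that the leaf directions form an invariant subspace
$\K_0\subset\K$. The word $w_Y$ expands $\K_0$, and $w_Z$ expands
$\K/\K_0=H_{q_Z}$. Apply an averaging word to $w_Z^n(x_1)$ and $w_Y^{n'}(x_2)$.
For large $n$, a small $x_1$ produces any given unit vector modulo $\K_0$. For
much larger $n'$, a small $x_2\in\K_0$ corrects the error.

Property (E) and the preceding statements also hold for all model geodesics
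with top $Z$ that are close to $\sigma$.

A \emph{transverse disk} at a point of a \Teich segment is a smooth disk of
real codimension two, centered at this point and transverse to the \Teich disk
of the segment. It may be arbitrarily small. Moving it to another time gives a
transverse disk at that time.

\begin{proof}[Proof of Theorem~\ref{Thm:Main}]
Take $R^k\to\infty$. Let $\U_k$ be the set of pairs that lie within $1/k$ of
$(\sigma(t_0),\sigma(t_4))$ in the chart $\iota_{R^k}$, and whose segment has a
principal spanning differential at time $t_1$. This set is open, and it is
nonempty by Corollary~\ref{Cor:Span}. The lengths of its segments tend to
$\frac12\log(t_4/t_0)$. We show that, for some $k$, all these segments are
rigid.

Otherwise there are convex sets $C_k\neq\T(S)$, each containing a segment from
$\U_k$ and a point outside its \Teich disk. Fix $k$, and let $x$ be the point
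of the segment at time $t_1$. Let $c(s)$, $s\geq0$, be the geodesic from $x$ to
the outside point. Then $c'(0)$ is not tangent to the \Teich disk.

Since the differential at $x$ is spanning, there are words $w_1,\dots,w_n$,
supported near $x$, whose operators send $c'(0)$ to a basis of the quotient of
$T_x\T(S)$ by the tangent line of the disk. Average the points $w_j(c(s_j))$ by
an iterated averaging word whose derivative is close to a convex combination
with positive weights. We get a smooth map of $(s_1,\dots,s_n)$ that sends the
positive orthant near $0$ into $C_k$. Near $0$, it is an immersion transverse
to the \Teich disk.

Take the image of a point of the open orthant very close to $0$, and join it to
the far endpoint of the segment. This gives a segment $\sigma_k\subset C_k$
with a transverse disk in $C_k$, and we can arrange that $\sigma_k$ converges
to $\sigma|_{[t_1,t_4]}$. By Proposition~\ref{Prop:Thick} below, along a
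subsequence $C_k$ contains $\iota_{R^k}(K)$ for a fixed seed $K$.
Theorem~\ref{Thm:Seed} then gives $C_k=\T(S)$, a contradiction.
\end{proof}

\begin{proposition}\label{Prop:Thick}
Let $R^k\to\infty$. Suppose that the convex set $C_k$ contains a segment
$\sigma_k$ and a transverse disk to it, and that
$\sigma_k\to\sigma|_{[t_1,t_4]}$. Then the limit interior of some subsequence
contains a seed.
\end{proposition}

We first enlarge the transverse disks. In a fixed holomorphic chart, use the
coordinates
\[
\K\times\C\ni(u,h)\longmapsto\sigma_k(1)+u+h\,\dot\sigma_k(1).
\]
A \emph{graph of radius $r$ and slope $\eta$} is the graph of a smooth function
$h$ on $\{|u|\le r\}$ with $h(0)=0$ and $\|Dh\|\le\eta$.

\begin{lemma}\label{Lem:Graph}
For every $\eta\in(0,1]$ there is an $r>0$ such that, for all large $k$, the
set $C_k$ contains a graph of radius $r$ and slope $\eta$. The same holds with
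$\sigma|_{[t_1,t_4]}$ replaced by any model segment near $\sigma$ that is
defined on a neighborhood of $I$.
\end{lemma}

\begin{proof}
Let $\Phi_k$ be the word in (E), evaluated along $\sigma_k$. These maps are
defined on a fixed neighborhood of the origin, and their second derivatives are
uniformly bounded. They preserve the \Teich disk of $\sigma_k$, and on it they
are $1$--Lipschitz, by the convexity of hyperbolic distance. So, for
$\mathbf u\in\K^2$ and $\mathbf h\in\C^2$,
\[
D\Phi_k(0)(\mathbf u,\mathbf h)
=(A_k\mathbf u,\ E_k\mathbf u+B_k\mathbf h),\qquad\|B_k\|\le1 .
\]
Here $E_k\to0$, because the limit preserves $\K$. For large $k$, the map $A_k$
has a right inverse $W_k$ of norm at most $1/8$.

Suppose $C_k$ contains a graph of radius $\rho$ and slope $\kappa$. For
$|u|\le8\rho$, apply $\Phi_k$ to the two points of this graph that lie over the
components of $W_ku$. This defines a map into $C_k$. There is a $\delta>0$,
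independent of $k$, such that the following holds when $k$ is large and
$(1+\kappa)^2\rho\le\delta$. The derivative of the first component of the map
is within $1/2$ of the identity, and that of the second has norm at most
$\kappa/8+\eta/4$. Hence $C_k$ contains a graph of radius $2\rho$ and slope
$\kappa/4+\eta/2$.

Put $r=\delta/16$ and fix a large $k$. The transverse disk, moved to time $1$,
contains graphs of some slope $\kappa_0$ and of every small radius. Start with
radius $\rho_0=2^{-n}r$, where $n$ is so large that
$2\kappa_0^2\rho_0\le\delta/2$ and $4^{-n}\kappa_0\le\eta/3$. After $j\le n$
steps the slope is $\kappa_j\le4^{-j}\kappa_0+2\eta/3$, and
\[
(1+\kappa_j)^2\,2^j\rho_0\le8r+2\kappa_0^2\rho_0\le\delta .
\]
So all $n$ steps are allowed, and they produce the required graph.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:Thick}]
The graphs have codimension two. We obtain the missing directions from a second
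geodesic.

Apply Lemma~\ref{Lem:Graph} with $\eta=1$. Let $u$ be a small multiple of a
fixed vector in $\K\setminus\K_0$. Along a subsequence, the points of the
graphs over $u$ converge. The $\T(Z)$--coordinate of the limit lies outside the
\Teich disk of $q_Z$. This remains true when we move the points to time $t_3$,
because that disk contains every geodesic through two of its points. Let
$\sigma'_k\subset C_k$ join $\sigma_k(t_2)$ to the moved point.

These segments converge to a model segment $\sigma'$, which is as close to
$\sigma|_{[t_2,t_3]}$ as we wish. The graph of slope $1$, moved to time $t_2$,
is transverse to $\sigma'_k$ too. So Lemma~\ref{Lem:Graph} applies to
$\sigma'$. Let $\K'(t)$ be the hyperplanes of $\sigma'$. At the common initial
point the two top differentials are not proportional, and so
$\K(t_2)+\K'(t_2)$ is the whole tangent space.

Fix $s\in(t_2,\min I)$ and choose $\nu$ with
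$\geo_\nu(\sigma'(t_2),\sigma'(1))=\sigma'(s)$. The two partial derivatives are
invertible, and they send $\K'(t_2)$ and $\K'(1)$ onto $\K'(s)$. Hence
$D\geo_\nu$ is surjective on $\K(t_2)\times\K'(1)$.

Take a graph for $\sigma_k$, moved to time $t_2$, and a graph for $\sigma'_k$.
Restrict $\geo_\nu^{R^k}$ to their product. If the slopes, and then the radii,
are chosen small, the derivative of this restriction is uniformly close to a
fixed surjection for all large $k$. So its image contains a fixed neighborhood
of $\sigma'(s)$. Thus $\sigma'(s)$ lies in the limit interior $D$. Joining this
neighborhood to the far endpoint of $\sigma'_k$ shows that
$\sigma'(I)\subset D$.

Finally, consider the model differentials with the same top component $q'_Z$ as
$\sigma'$. Their leaves move independently of each other. Let $z$ be the
surface of $q_Z'$, and let $e^{c_j}$ be its leading coefficient at $z_j$, with
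the branch for which the $j$th leaf of $\sigma'(1)$ lies in $\B-c_j$. By
\eqref{Eq:Contract}, every point of $\{z\}\times\prod(\overline\B-c_j)$ is
obtained from a point arbitrarily close to $\sigma'(1)$ by applying $w_Y$
finitely many times along $\sigma'$. By Corollary~\ref{Cor:Limit}, this compact
set lies in $D$. Since $D$ is open, it contains a seed.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}]
We may assume that $\U$ is invariant under $\Mod(S)$. A segment that contains a
rigid segment is rigid, and the directions at $x$ whose rays contain a pair
from $\U$ form an open set. It suffices to show that this set has full measure.

Fix a compact set $\U'\subset\U$ with nonempty interior. The \Teich flow on
moduli space is ergodic \cite{M82,Ve}. So almost every ray in $\T(S)$ contains
translates of pairs from $\U'$ at arbitrarily late times. The invariant measure
is locally equivalent to a product of Thurston measures and arc length. Hence
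almost every projective measured foliation is the vertical foliation of such a
ray.

Almost every foliation is uniquely ergodic \cite{M82} and has no saddle
connections. Any two rays with the same such vertical foliation are asymptotic,
with distance tending to zero \cite{M80}. So, for almost every foliation, the
ray from $x$ contains a pair from $\U$. The map from directions at $x$ to
foliations is a local diffeomorphism at principal differentials, because taking
real parts identifies $F$ with $H^1_-$. It therefore pulls null sets back to
null sets.
\end{proof}

\section{The Convex Hull of Three Points}

We use the following case of a result of Klarreich
\cite[Proposition~5.1]{Kl}. Suppose that two sequences converge, in the
compactification of $\T(S)$ by rays from a point, to distinct minimal uniquely
ergodic foliations. Then the segments between them converge to the \Teich line
determined by these foliations.

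\begin{proof}[Proof of Theorem~\ref{B}]
Let $x_1(r),x_2(r),x_3(r)$ be the three points. As in the previous proof, the
first two directions almost surely have distinct minimal uniquely ergodic
foliations, and the line they determine contains a pair from $\U$. So, almost
surely, $[x_1(r),x_2(r)]$ is rigid for all large $r$.

For fixed $r$, Lemma~\ref{Lem:Jacobi} shows that $x_3(r)$ is an immersive
function of a principal direction. So it lies in the \Teich disk through
$x_1(r)$ and $x_2(r)$ with probability zero.
\end{proof}

The inequality of Lenzhen and Rafi says that $f(y)\le{\sf K}\max(f(x),f(z))$
for $y\in[x,z]$, where $f$ is the extremal or the hyperbolic length of a curve.
The constant cannot be removed by passing to another notion of length.

\begin{corollary}
Let $S$ be as in Theorem~\ref{B}. Every function $f\colon\T(S)\to\R$ that
satisfies this inequality with ${\sf K}=1$ is bounded above, and every
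geodesically convex function is constant.
\end{corollary}

\begin{proof}
The sublevel sets of $f$ are convex, and one of them contains a triple whose
hull is $\T(S)$. A convex function that is bounded above is constant on every
line.
\end{proof}

\section{Examples}

The first example proves Theorem~\ref{C}. The second shows the limits of
Theorem~\ref{A}.

\begin{example}[Groups with no proper invariant convex set]
The lines that contain a pair from $\U$ form an open dense set, and axes of
pseudo-Anosov maps are dense \cite{Ve}. Let $\phi$ have such a line as its
axis, and let $C$ be a nonempty $\phi$--invariant convex set. For $x\in C$, the
points $\phi^{\pm n}(x)$ stay at a bounded distance from the axis, and they
converge to its two foliations \cite[Theorem~1.2]{Kl}. So the segments
$[\phi^{-n}(x),\phi^n(x)]\subset C$ converge to the axis and are eventually
rigid. If $C\neq\T(S)$, then $C$ lies in a single \Teich disk. This disk is
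closed, so it contains the axis, and it is the disk of $\phi$. This proves the
first part of Theorem~\ref{C}.

Now take a conjugate $\psi$ of $\phi$ with a different disk. High powers of
$\phi$ and $\psi$ generate a convex cocompact free group \cite{FM}. A nonempty
proper convex set invariant under this group would be infinite and would lie in
both disks. But two distinct \Teich disks share at most one point.
\end{example}

\begin{example}[Segments that are not rigid]\label{Ex:sharp}
The fixed set in $\T(S)$ of an orientation-reversing involution of $S$ is
convex, because geodesics are unique. It has half the dimension of $\T(S)$ and
contains complete lines. If $\dim_\C\T(S)\geq3$, it does not lie in a \Teich
disk, so no segment of these lines is rigid. Thus some directions must be
excluded in Theorem~\ref{A}.

Next, realize $\T(S)$ as a bounded domain by the Bers embedding. Cauchy's
estimate on \Teich disks bounds the acceleration of unit speed geodesics, and
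near a given point $x_0$ their Euclidean speed is bounded below. So
$|x-x_0|^2$ is strictly convex along geodesics near $x_0$, and small Euclidean
balls about $x_0$ are convex. Hence no sufficiently short segment through $x_0$
is rigid.
\end{example}

\end{document}
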